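# From thick spray equations to the two-fluid model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the hydrodynamic limit proposed by Desvillettes and Mathiaud, from thick spray equations with inelastic collisions to the two-fluid model with a common pressure. The particles are three-dimensional hard spheres with a fixed restitution coefficient, larger than an absolute constant. The gas may be inviscid or viscous. For analytic data, with no smallness, preparation or Penrose assumption, we construct solutions on a time interval independent of the Knudsen number $\varepsilon$. The macroscopic fields converge at rate $\varepsilon$, and the spread in velocity has exact order $\varepsilon/(\varepsilon+t)$. The proof uses analytic norms built on the similarity group of phase space, in which the stability of homogeneous cooling applies without loss of derivatives.

## 1. Introduction and main results

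### 1.1. System and notations

Dense suspensions are described by two families of models. In the first, the particles have a distribution function $f(t,x,v)\ge0$. For $x,v\in\mathbb R^3$, the *thick spray* system with Knudsen number $\varepsilon$ is
$$
\tag{TS$_\varepsilon$}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v[f(u-v-\nabla_xp)]=\varepsilon^{-1}Q(f,f),\\
\partial_t(\alpha\varrho)+\operatorname{div}(\alpha\varrho u)=0,\\
\partial_t(\alpha\varrho u)+\operatorname{div}(\alpha\varrho u\otimes u)+\alpha\nabla p=j_f-\rho_fu,\\
\partial_t(\alpha\varrho\mathfrak e)+\operatorname{div}(\alpha\varrho\mathfrak eu)+p\,(\partial_t\alpha+\operatorname{div}(\alpha u))=\int|u-v|^2f\,dv .
\end{cases}
$$
Here $\rho_f=\int f\,dv$ and $j_f=\int vf\,dv$. The gas has volume fraction $\alpha=1-\rho_f$, density $\varrho$, velocity $u$ and internal energy $\mathfrak e$. The pressure $p=p(\varrho,\mathfrak e)$ is real analytic on $(0,\infty)^2$. Barotropic laws are included, the last equation being then decoupled.

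The particles collide as hard spheres with restitution coefficient $\lambda\in(0,1)$. With $\beta=(1+\lambda)/2$, set
$$
\int Q^+(g,h)\varphi\,dv=\iiint_{\mathbb R^6\times\mathbb S^2}|(v-v_*)\cdot n|\,g(v)h(v_*)\,\varphi\big(v-\beta((v-v_*)\cdot n)n\big)\,dn\,dv_*dv,
$$
$$
\nu[h](v)=2\pi\int|v-v_*|h(v_*)\,dv_*,\qquad 2Q(g,h)=Q^+(g,h)+Q^+(h,g)-g\nu[h]-h\nu[g].
$$
The function $Q(g,h)$ has zero mass and momentum, and collisions dissipate kinetic energy.

In the second family, the particles form a fluid with volume fraction $\rho=1-\alpha$ and velocity $w$. The *two-fluid model* with a common pressure [IH] is
$$
\tag{TF}
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho w)=0,\qquad \partial_t(\alpha\varrho)+\operatorname{div}(\alpha\varrho u)=0,\\
\partial_t(\rho w)+\operatorname{div}(\rho w\otimes w)+\rho\nabla p=\rho(u-w),\\
\partial_t(\alpha\varrho u)+\operatorname{div}(\alpha\varrho u\otimes u)+\alpha\nabla p=\rho(w-u),\\
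\partial_t(\alpha\varrho\mathfrak e)+\operatorname{div}(\alpha\varrho\mathfrak eu)+p\,(\partial_t\alpha+\operatorname{div}(\alpha u))=\rho|u-w|^2 .
\end{cases}
$$
Desvillettes and Mathiaud [DM] argued formally that the first description turns into the second as $\varepsilon\to0$. Our purpose is to prove it.

We write $\langle z\rangle=(1+|z|^2)^{1/2}$. Unless stated otherwise, constants may depend on $\lambda$, $p$ and the data, but not on $\varepsilon$.

### 1.2. Assumptions and main result

Let $\Gamma_r=\{z\in\mathbb C^3:|\operatorname{Im}z|<r\langle\operatorname{Re}z\rangle\}$.

**Definition 1.1.** Real data $(f^{\rm in},\varrho^{\rm in},u^{\rm in},\mathfrak e^{\rm in})$ are *admissible* if, for some $r>0$:

- $\varrho^{\rm in},u^{\rm in},\mathfrak e^{\rm in}$ extend to bounded holomorphic functions on $\Gamma_r$;
- $f^{\rm in}$ extends holomorphically to $\Gamma_r\times\Gamma_r$, with $|f^{\rm in}(x,v)|\le Ce^{-r|\operatorname{Re}v|}$;
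- at real points, $f^{\rm in}\ge0$, $\ r\le\rho_{f^{\rm in}}\le1-r$, and $\varrho^{\rm in},\mathfrak e^{\rm in}\ge r$.

We set $\rho^{\rm in}=\rho_{f^{\rm in}}$ and $w^{\rm in}=j_{f^{\rm in}}/\rho^{\rm in}$. Examples are finite sums of local Maxwellians whose parameters are constants plus Gaussian bumps, of any size compatible with the pointwise bounds and with temperatures bounded below.

**Theorem 1.2.** *There is an absolute constant $\lambda_0\in(0,1)$ with the following property. Let $\lambda\in[\lambda_0,1)$ and let the data be admissible. Then there are $T,C>0$ and a solution $W=(\rho,w,\varrho,u,\mathfrak e)$ of* (TF) *on $[0,T]$, analytic in $x$, with initial value $(\rho^{\rm in},w^{\rm in},\varrho^{\rm in},u^{\rm in},\mathfrak e^{\rm in})$, such that for all $\varepsilon\in(0,T]$:*

1. *System* (TS$_\varepsilon$) *has a solution on $[0,T]$ with these data, with $f^\varepsilon\ge0$ and $\rho_{f^\varepsilon},\alpha^\varepsilon,\varrho^\varepsilon,\mathfrak e^\varepsilon\ge1/C$.*

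2. *The fields $W^\varepsilon=(\rho_{f^\varepsilon},\,j_{f^\varepsilon}/\rho_{f^\varepsilon},\,\varrho^\varepsilon,u^\varepsilon,\mathfrak e^\varepsilon)$ satisfy*
$$\|\partial_x^\gamma(W^\varepsilon-W)\|_{L^\infty([0,T]\times\mathbb R^3)}\le C^{1+|\gamma|}\gamma!\,\varepsilon\qquad\text{for all }\gamma\in\mathbb N^3.$$

3. *With $h=\varepsilon/(\varepsilon+t)$, we have on $[0,T]\times\mathbb R^3$*
$$f^\varepsilon\le Ch^{-3}\exp\Big(-\frac1C\Big|\frac{v-w}{h}\Big|^{3/4}\Big),\qquad \frac{h^2}{C}\le\int|v-w|^2f^\varepsilon\,dv\le Ch^2 .$$

The gas equations hold classically and the kinetic equation holds in distributions. Item 3 is a local form of Haff's cooling law. It gives $f^\varepsilon\rightharpoonup\rho\,\delta_{v=w}$ for $t>0$, with the optimal rate. Section 6 extends the theorem to a viscous gas, uniformly in the viscosity.

The restriction on $\lambda$ enters only through the space homogeneous equation in self-similar variables,
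$$\partial_sg+\operatorname{div}_\xi(\xi g)=Q(g,g).\tag{1.1}$$
A *centered datum* is a nonzero function $g\ge0$ of $\xi$, with zero momentum, bounded by $Ce^{-c|\xi|}$ for some $C,c>0$.

**Definition 1.3.** We say that *cooling is stable* for $\lambda$ if (1.1) has a stationary solution $G\ge0$, with mass one and zero momentum, such that:

- **(C1)** every solution issued from a centered datum of mass one tends to $G$ in $L^1$;
- **(C2)** for some $a_*>0$, the semigroup of $\mathcal Lh=2Q(G,h)-\operatorname{div}_\xi(\xi h)$ decays exponentially on the functions of zero mass and momentum in $L^1(e^{a_*|\xi|^{1/2}}d\xi)$.

**Theorem 1.4.** *The conclusions of Theorem 1.2 hold for every $\lambda\in(0,1)$ for which cooling is stable.*

In Appendix A we deduce from Mischler and Mouhot [MM2] that cooling is stable for all $\lambda\in[\lambda_0,1)$. Theorem 1.2 thus follows from Theorem 1.4.

**Remark 1.5 (analyticity).** For a barotropic gas with $c^2=p'(\varrho)>0$, the acoustic speeds $z$ of (TF) in the direction $n$ solve
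$$\frac1{c^2}=\frac1{(z-u\cdot n)^2}+\frac{\rho\varrho/\alpha}{(z-w\cdot n)^2}.$$
Two of them are not real when $0<|(u-w)\cdot n|<c\,(1+(\rho\varrho/\alpha)^{1/3})^{3/2}$. This happens for some $n$ as soon as $u\ne w$. The limit system is then ill-posed in Sobolev spaces (see [Me]), which is the reason for the analytic framework.

**Remark 1.6 (scope).** For $\lambda<\lambda_0$, our result is conditional on (C1)–(C2). Definition 1.1 excludes particle vacuum and nonconstant periodic data. As in [EHK], the particles carry no internal energy, whereas [DM] includes one.

### 1.3. Overview of related works

Thick spray models go back to O'Rourke [OR]. Their linear stability is studied in [BDD], and their linear ill-posedness at unstable profiles in [BDFG]. Ertzbischoff and Han-Kwan [EHK] proved local Sobolev well-posedness for a viscous gas and Penrose stable data. Their Section 9 allows inelastic collisions at a fixed Knudsen number. These estimates do not survive the limit $\varepsilon\to0$, in which $f$ collapses to a Dirac mass.

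Hydrodynamic limits are known for thin sprays, where the coupling loses no derivative; see for instance [GJV, MV]. For inelastic particles alone, Jabin and Rey [JR] obtained pressureless gas dynamics in dimension one. Alonso, Lods and Tristani [ALT] treated hard spheres near equilibrium, with $\lambda\to1$ as $\varepsilon\to0$. We know of no earlier rigorous hydrodynamic limit for thick sprays.

Several ideas below are borrowed. Analytic norms were used for singular kinetic limits by Nishida [Ni], Ukai and Asano [UA], and Grenier [Gr]. Velocity rescaling for granular flows appears in [FR]. Our norms are those of Nelson's analytic vectors [Ne], applied to commuting vector fields of the type used in [Sm]. The passage from integral to pointwise bounds is in the spirit of [GPV, Gu].

### 1.4. Strategy of the proof

We follow the collapse of $f$ by writing $v=w+\sigma(t)\xi$, with $\sigma\simeq\varepsilon/(\varepsilon+t)$. In these variables, collisions occur at the rate $1/(\varepsilon+t)$. Three difficulties arise.

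*The number of collisions is unbounded.* It is of order $\log(1/\varepsilon)$, so Grönwall's lemma would lose a power of $\varepsilon$ per derivative. We linearize around the homogeneous cooling flow, with $x$ as a parameter, and use its stability (Section 3).

*The natural notions of analyticity conflict.* The moving frame creates the term $(\xi\cdot\nabla w)\cdot\nabla_\xi$, whose control requires rotations and dilations in $\xi$. Commuting these with $\xi\cdot\nabla_x$ costs a derivative and a moment at once. We therefore rotate and dilate $x$ and $\xi$ *together*. The resulting fields commute with transport and with collisions. They still control the frame term, because $\nabla w=O(\langle x\rangle^{-1})$ (Section 2).

*Momentum is unstable in self-similar variables.* It grows like $\varepsilon+t$. We divide all perturbations by this factor, which makes the mode neutral (Section 4).

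The solution is then obtained by one contraction argument, and Section 5 passes to the limit.

## 2. Preliminaries

For $q\in(1/2,1)$, let $M_q(\xi)=e^{-|\xi|^q}$ and let $X_q$ be the space with norm $\|h\|=\|h/M_q\|_{L^\infty_{x,\xi}}$. We also set
$$\|h\|^-=\|\langle\xi\rangle^{-1}h\|,\qquad |h|_1=\|h\|_{L^\infty_xL^1_\xi}.$$
We drop the index $q$ when it is fixed.

### 2.1. The collision operator

Let $\kappa=1/\beta-1>0$, and let $\mathcal Rh(n,y)$ be the integral of $h$ over the plane $\{v\cdot n=y\}$. In the definition of $Q^+$, split $v_*$ into its components along $n$ and $n^\perp$. This gives the Carleman formula
$$
Q^+(g,h)(\xi)=\frac2{\beta^2}\int_{\mathbb S^2}\int_0^\infty g(v)\,\mathcal Rh(n,y)\,r\,dr\,dn,\qquad v=\xi-rn,\quad y=\xi\cdot n+\kappa r.\tag{2.1}
$$
Note that $r\,dr\,dn=dv/|v-\xi|$, and that
$$\varpi^2:=|v|^2+y^2=|\xi|^2+(r-y)^2+2\kappa r^2.\tag{2.2}$$

**Lemma 2.1.** *Let $\eta\in(0,1)$.*

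(a) *$Q^+(M,M)\le C\langle\xi\rangle^{1-q}M$. In particular, $\|Q(g,h)\|^-\le C\|g\|\|h\|$.*

(b) *If $\|g\|\le L$, then*
$$\|Q^+(g,h)\|^-+\|Q^+(h,g)\|^-+\|g\nu[h]\|^-\le\eta\|h\|+C_{\eta,L}|h|_1.$$

(c) *If $0\le h\le g$, then*
$$\|Q^+(h,g)\|^-\le C\|g\|\big(\eta|g|_1+\eta^{-1}|\langle\xi\rangle h/M|_1\big).$$

*Proof.* Let $\Phi(t)=\langle t\rangle^{2-q}e^{-t^q}$. We have $\mathcal RM(n,y)=2\pi\int_{|y|}^\infty te^{-t^q}dt\le C\Phi(|y|)$, and $\Phi(t')\le C\Phi(t)$ for $t'\ge t$.

(a) For $|\xi|\le1$, it suffices to bound $\mathcal RM$ by a constant. Let $|\xi|\ge1$. By concavity,
$$|v|^q+|y|^q\ge\varpi^q+\tfrac12\min(|v|,|y|)^q.$$
Where $|v|\le|y|$, this gives $M(v)\Phi(|y|)\le C\Phi(|\xi|)e^{-|v|^q/2}$. The integral against $dv/|v-\xi|$ is at most $C\Phi(|\xi|)/|\xi|$.

Where $|y|\le|v|$, it gives $M(v)\Phi(|y|)\le Ce^{-\varpi^q}e^{-|y|^q/4}$. At fixed $r$, the image of $dn$ in the variable $y$ has density at most $2\pi/|\xi|$. With $z=r-y$ and (2.2), this region contributes at most
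$$\frac C{|\xi|}\iint(|y|+|z|)\,e^{-|y|^q/4}\,e^{-(|\xi|^2+z^2)^{q/2}}\,dy\,dz\le\frac{C\,\Phi(|\xi|)}{|\xi|}.$$

(b) For $|\xi|\ge R$, (a) bounds the gain terms by $CLR^{-q}\|h\|\langle\xi\rangle M$. For $|\xi|\le R$, formula (2.1) gives
$$|Q^+(h,g)|\le CL\int\frac{|h(v)|}{|v-\xi|}\,dv,\qquad |Q^+(g,h)|\le C\kappa^{-1}L(1+R)|h|_1.$$
For the second bound we used $\int|\mathcal Rh|\,dr\le\kappa^{-1}|h|_1$. Finally, $|g\nu[h]|\le CL\langle\xi\rangle M\int\langle v\rangle|h|$. Both remaining integrals of $h$ are at most $\eta'\|h\|+C_{\eta'}|h|_1$, for any $\eta'>0$. Choose $R$, then $\eta'$.

(c) For $r\le\eta$, use $h(v)\le3\|g\|M(\xi)$ and $\int_0^\eta r\,\mathcal Rg\,dr\le\eta\kappa^{-1}|g|_1$. For $r\ge\eta$, use
$$\mathcal Rg\le C\|g\|\Phi(\varpi)e^{|v|^q}\le C\|g\|\frac{\Phi(|\xi|)}{M(v)},\qquad \frac1{|v-\xi|}\le\frac{C\langle v\rangle}{\eta\langle\xi\rangle}.\qquad\square$$

### 2.2. Linear transport estimates

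For $\varepsilon\ge0$, set $\mathcal P=\partial_s+\varepsilon\,\xi\cdot\nabla_x+\operatorname{div}_\xi(\xi\,\cdot)$.

**Lemma 2.2.** *Let $d\ge c_0|\xi|+\Lambda$, with $c_0>0$ and $\Lambda\ge0$. The solution of $\mathcal Pk+dk=F_1+F_2$ on $[0,s_1]$ satisfies*
$$\sup\|k\|\le C(c_0,q)\Big(\|k(0)\|+\sup\Big\|\frac{F_1}{\langle\xi\rangle+\Lambda}\Big\|+\int_0^{s_1}\|F_2\|\,ds\Big).$$

*Proof.* Choose $R$ such that $q|\xi|^q\le c_0|\xi|/2$ for $|\xi|\ge R$. The weight $m=\exp((|\xi|^q-R^q)_+)$ is comparable to $1/M$. Along the curves $(\dot x,\dot\xi)=(\varepsilon\xi,\xi)$,
$$\frac d{ds}(mk)=-\tilde d\,mk+m(F_1+F_2),\qquad\tilde d=3+d-q|\xi|^q\mathbf 1_{|\xi|>R}\ge c(\langle\xi\rangle+\Lambda).$$
Integrate, using $\int_0^s\tilde d\,e^{-\int_{s'}^s\tilde d}\,ds'\le1$. $\square$

**Lemma 2.3.** *Let $\theta\ge0$. Let $b(s,x,\xi)$ be real, bounded in $X_{q'}$ for some $q'>q$, with $\int b\,d\xi\ge c_0>0$. The Cauchy problem for*
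$$\mathcal Pk+\theta k-2Q(b,k)=F_1+F_2\tag{2.3}$$
*has a unique solution bounded in $X_q$ on $[0,s_1]$, whenever the right side below is finite. With $\Lambda,C$ independent of $\varepsilon$ and $s_1$,*
$$\sup e^{-\Lambda s}\|k\|\le C\Big(\|k(0)\|+\sup e^{-\Lambda s}\|F_1\|^-+\int_0^{s_1}e^{-\Lambda s}\|F_2\|\,ds\Big).$$

*Proof.* Write $2Q(b,k)=Kk-\nu[b]k$, where $Kk=Q^+(b,k)+Q^+(k,b)-b\nu[k]$. We have $\nu[b]\ge2\pi c_0|\xi|-C$. Lemma 2.1(a) and $q'>q$ give $|Kk|\le C\langle\xi\rangle^{1-q}M\|k\|$.

Apply Lemma 2.2 to $e^{-\Lambda s}k$. Since $\langle\xi\rangle^{1-q}/(\langle\xi\rangle+\Lambda/2)\le C\Lambda^{-q}$, the term $Kk$ is a contraction for large $\Lambda$. $\square$

### 2.3. The cooling variables

Define
$$\tau(t)=\varepsilon+1-e^{-t},\qquad s=\log\frac\tau\varepsilon,\qquad\mu=\frac{ds}{dt}=\frac{e^{-t}}\tau,\qquad\sigma=\varepsilon\mu=e^{-t-s}.$$
Then $\sigma(0)=1$ and $\sigma'/\sigma=-1-\mu$. For $t,\varepsilon\le1$ we have $\tau\simeq\varepsilon+t$ and $\sigma\simeq\varepsilon/(\varepsilon+t)$. We regard functions of $t$ as functions of $s$ when convenient.

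We introduce an auxiliary velocity $w=w^\varepsilon$, solving
$$\partial_tw+w\cdot\nabla w=u-w-\nabla p,\qquad w(0)=w^{\rm in},\tag{2.4}$$
and we set
$$f(t,x,v)=\sigma^{-3}g(t,x,\xi),\qquad\xi=(v-w)/\sigma.$$
Along particle trajectories, $\dot x=w+\sigma\xi$ and $\dot\xi=\mu\xi-\xi\cdot\nabla w$. The pressure gradient and the drag have both disappeared. Since $Q(f,f)=\sigma^{-2}Q(g,g)$, the kinetic equation becomes
$$\mathcal Pg=Q(g,g)+\mu^{-1}\mathcal T_wg,\qquad\mathcal T_wg=-w\cdot\nabla_xg+(\xi\cdot\nabla w)\cdot\nabla_\xi g.\tag{2.5}$$

Let $\rho=\int g\,d\xi$, $\ J=\int\xi g\,d\xi$, and $j=\rho w+\sigma J$. Equation (2.5) implies $\partial_t\rho+\operatorname{div}j=0$. The gas equations are therefore equivalent to
$$
\tag{2.6}
\begin{aligned}
(\partial_t+u\cdot\nabla)\varrho&=-\frac\varrho\alpha\operatorname{div}(j+\alpha u),\\
(\partial_t+u\cdot\nabla)u&=-\frac{\nabla p}\varrho+\frac{j-\rho u}{\alpha\varrho},\\
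(\partial_t+u\cdot\nabla)\mathfrak e&=\frac1{\alpha\varrho}\Big(\rho|u-w|^2-2\sigma(u-w)\cdot J+\sigma^2\!\int|\xi|^2g\,d\xi-p\operatorname{div}(j+\alpha u)\Big).
\end{aligned}
$$
We abbreviate (2.4) and (2.6) as $\partial_tU=\mathcal F(t,U,g)$, where $U=(w,\varrho,u,\mathfrak e)$.

The initial datum $g^{\rm in}(x,\xi)=f^{\rm in}(x,w^{\rm in}(x)+\xi)$ has zero momentum. By Cauchy's estimates, $\rho^{\rm in}$ stays away from $0$ on a thinner cone $\Gamma_{r'}$, where $w^{\rm in}$ is bounded and $|\operatorname{Im}w^{\rm in}|\le Cr'$. After decreasing $r$, we may thus assume that $w^{\rm in}$ and $g^{\rm in}$ have the holomorphic extensions and upper bounds of Definition 1.1.

### 2.4. Vector fields and analytic norms

For $\ell>0$, $O\in SO(3)$ and $x_0\in\mathbb R^3$, consider
$$g(x,\xi)\longmapsto\ell^4g(\ell Ox+x_0,\ell O\xi).\tag{2.7}$$
These maps commute with $\mathcal P$ and with $Q$, and they preserve the condition of zero momentum. Their generators are $\partial_{x_j}$, $\Omega_{jk}$ and $S+4$, where
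$$\Omega_{jk}=x_j\partial_{x_k}-x_k\partial_{x_j}+\xi_j\partial_{\xi_k}-\xi_k\partial_{\xi_j},\qquad S=x\cdot\nabla_x+\xi\cdot\nabla_\xi.$$
We denote any of them by $D$, and by $D^I$ the product along a word $I$ of length $|I|$. On *coefficients* (macroscopic fields and multipliers) we drop the factor $\ell^4$, that is, we use $S$ instead of $S+4$. Then
$$[D,\mathcal P]=0,\qquad DQ(g,h)=Q(Dg,h)+Q(g,Dh),\qquad D(cg)=(Dc)g+c\,Dg.$$

Coefficients are measured in $L^\infty$ and distribution functions in $X_q$. We call $F$ *tame* if $\|D^IF\|\le C^{1+|I|}|I|!$ for all $I$, uniformly in time and in $\varepsilon$.

Bounded holomorphic functions on $\Gamma_r$ are tame. Indeed, for $|I|=n$, let $\pi_z=e^{z_1D_{i_1}}\cdots e^{z_nD_{i_n}}$. It acts through a substitution $(x,\xi)\mapsto(Ax+x_0,A\xi)$ with $|A-\mathrm{Id}|+|x_0|\le C\sum|z_j|$. For complex $z$ with $\sum|z_j|\le r_0$, where $r_0$ is small and independent of $I$, real points are sent into $\Gamma_r\times\Gamma_r$. Cauchy's formula on the polydisc of radius $r_0/n$ bounds
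$$D^IF=\partial_{z_1}\cdots\partial_{z_n}\pi_zF\big|_{z=0}\tag{2.8}$$
by $C(n/r_0)^n$.

The next lemma shows that these fields control the frame term.

**Lemma 2.4.** *$\mathcal T_wg$ is a finite sum of terms $c\,(D^Iw_j)\,Dg$, with $|I|\le1$ and $c(x,\xi)$ tame.*

*Proof.* The term $w\cdot\nabla_xg$ has this form. For the other one, use
$$\xi_i\partial_{\xi_j}=\frac{\xi_i\xi_j}{|\xi|^2}(S-x\cdot\nabla_x)+\sum_k\frac{\xi_i\xi_k}{|\xi|^2}\big(\Omega_{kj}-x_k\partial_{x_j}+x_j\partial_{x_k}\big).$$
This produces terms $\partial_iw_j\,Dg$, $\ \partial_iw_j\,g$ and $(x_k\partial_iw_j)\,\partial_{x_l}g$. The terms $\partial_iw_j\,g$ come only from replacing $S$ by $S+4$; we allow them in the statement by letting $Dg$ also stand for $g$. On functions of $x$,
$$x_k\partial_i=\frac{x_k}{\langle x\rangle^2}\Big(\partial_i+x_iS+\sum_lx_l\Omega_{li}\Big).$$
The coefficients in $x$ are bounded and holomorphic on a cone. The coefficients in $\xi$ span a finite-dimensional space of bounded functions, invariant under every $D$. All are therefore tame. $\square$

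Given $\delta,T\in(0,1]$, we define
$$[F]_n=\max_{|I|=n}\,\sup_{0\le t\le T}e^{-nt/T}\|D^IF(t)\|,\qquad N_i(F)=\sum_{n\ge0}(1+n)^i\frac{\delta^n}{n!}[F]_n\quad(i=0,1).$$
For distribution functions we take $q=3/4$ here, and $[F]_n^-$, $N_i^-$ refer to $\|\cdot\|^-$. If $F$ is tame and $\delta$ is small, then $N_1(F)\le C$, and the terms with $n\ge1$ sum to $O(\delta)$.

**Lemma 2.5.** *The following hold, with constants independent of $\delta$, $T$ and $\varepsilon$.*

(a) *$N_i(cF)\le N_i(c)N_i(F)$ and $N_i^-(Q(g,h))\le CN_i(g)N_i(h)$. If $\psi(\xi)$ is a polynomial of degree at most two, then $N_i(\int\psi g\,d\xi)\le C_\psi N_i(g)$.*

(b) *$N_0(DF)\le(e/\delta)N_1(F)$.*

(c) *$N_1(\int_0^tF)\le2TN_0(F)$ and $N_1(\tau^{-1}\int_0^t\tau F)\le2TN_0(F)$.*

(d) *Let $\Psi$ be real analytic near a compact set $\mathsf K$. There is $r_1>0$ such that $N_0(\Psi(Z))\le C$ whenever $Z$ takes values in $\mathsf K$ and $N_0(Z)-[Z]_0\le r_1$.*

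*Proof.* The first two claims in (a) follow from the Leibniz rule and Lemma 2.1(a). For moments, integration by parts gives $D\int\psi g=\int\psi Dg+\int\psi_Dg$, where $\psi\mapsto\psi_D$ is linear on polynomials of degree at most two. Hence $[\int\psi g]_n\le C\sum_j\binom njC^j[g]_{n-j}$.

Item (b) follows from $[DF]_n\le e[F]_{n+1}$. Item (c) follows from the monotonicity of $\tau$ and from
$$\int_0^te^{-n(t-t')/T}dt'\le\frac{2T}{1+n}\qquad(t\le T).\tag{2.9}$$
For (d), Faà di Bruno's formula and $|d^j\Psi|\le C^{j+1}j!$ give $N_0(\Psi(Z))\le\sum_jC^{j+1}(N_0(Z)-[Z]_0)^j$. $\square$

The same computations, without the weights $e^{-nt/T}$, show that products, moments, derivatives and analytic functions of tame functions are tame.

## 3. Analysis of the cooling process

From now on, we assume that cooling is stable for $\lambda$. The scaling $g\mapsto\rho^4g(\rho\,\cdot)$ preserves (1.1) and multiplies the mass by $\rho$. Thus (C1) holds for mass $\rho$ with the profile $G_\rho=\rho^4G(\rho\,\cdot)$. Likewise, (C2) holds for the linearization $\mathcal L_\rho$ at $G_\rho$, in the space $E_\rho=L^1(e^{a_*|\rho\xi|^{1/2}}d\xi)$, with the same constants.

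We use two standard facts, valid for all $\lambda$. First, a centered datum generates a unique global nonnegative solution of (1.1), continuous in $L^1(\langle\xi\rangle^2d\xi)$ with locally bounded third moment, which keeps its mass and its zero momentum [MMR]. Second, this solution satisfies [MM1, Proposition 3.1]
$$\sup_{s\ge0}\int g(s,\xi)\,e^{|\xi|^q}d\xi<\infty\qquad\text{for every }q<1.\tag{3.1}$$
By Jensen's inequality, $\nu[g]\ge2\pi\rho|\xi|$.

### 3.1. Pointwise bounds

**Lemma 3.1.** *The solution $g$ issued from a centered datum is bounded on $\mathbb R_+$ in every $X_q$. In particular, $G\in X_q$.*

*Proof.* Let $g_0=0$, and define $g_{j+1}$ by
$$\mathcal Pg_{j+1}+\nu[g]g_{j+1}=Q^+(g_j,g_j),\qquad g_{j+1}(0)=g(0).$$
By induction, $0\le g_j\le g_{j+1}\le g$.

Let $A_L(s)=\{|\xi|\le L,\ g(s,\xi)\le L\}$. By (C1), the trajectory of $g$ is relatively compact in $L^1$, hence uniformly integrable. Together with (3.1), this gives
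$$\sup_s\int_{A_L(s)^c}\langle\xi\rangle g/M\,d\xi\longrightarrow0\qquad(L\to\infty).$$
Apply Lemma 2.1(c) to $Q^+(g_j\mathbf 1_{A_L^c},g_j)$, choosing first its parameter and then $L$. Apply Lemma 2.1(b) to $Q^+(g_j\mathbf 1_{A_L},g_j)$. For any $\eta>0$, we obtain
$$\|Q^+(g_j,g_j)\|^-\le\eta\|g_j\|+C_\eta,$$
uniformly in $j$ and $s$. For small $\eta$, Lemma 2.2 yields $\sup\|g_{j+1}\|\le C+\frac12\sup\|g_j\|$. The increasing limit $g_\infty$ is therefore bounded in $X_q$.

The difference $h=g-g_\infty\ge0$ vanishes initially and satisfies $\mathcal Ph+\nu[g]h\le Q^+(h,g)+Q^+(g,h)$. Test this with $\langle\xi\rangle^2$. Since collisions do not increase energy,
$$\frac d{ds}\int\langle\xi\rangle^2h\le2\int|\xi|^2h+2\pi\iint|\xi-\xi_*|\,h(\xi)\,g(\xi_*)\langle\xi_*\rangle^2\le C\int\langle\xi\rangle^2h.$$
Hence $h=0$. $\square$

### 3.2. The uniform linear estimate

A *cooling background* is a function $b(s,x,\xi)\ge0$ with the following properties:

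- it is bounded on $\mathbb R_+$ in every $X_q$ and has zero momentum;
- its mass $\rho(x)$ is independent of $s$ and lies in a compact subset of $(0,\infty)$;
- $|b(s)-G_\rho|_1\to0$ as $s\to\infty$.

We write $\mathfrak mk=\int(1,\xi)\,k\,d\xi$.

**Proposition 3.2.** *Let $b$ be a cooling background and $\theta\in\{0,1\}$. If $k$ solves (2.3) and is bounded in $X_q$ on $[0,s_1]$, then*
$$\sup_{[0,s_1]}\|k\|\le C\Big(\|k(0)\|+\sup_{[0,s_1]}\big(\|F_1\|^-+\|\mathfrak mk\|_{L^\infty_x}\big)+\int_0^{s_1}\big(\|F_2\|+\varepsilon\|\nabla_xk\|\big)ds\Big),$$
*with $C$ independent of $s_1$ and $\varepsilon$.*

*Proof.* Let $\mathsf R$ be the quantity in parentheses, and let $y(s)=\sup_{[0,s]}\|k\|$.

**Step 1: the strong norm.** Apply Lemma 2.2 with $d=\nu[b]+\theta$, and estimate $Kk$ by Lemma 2.1(b). After absorbing the small term,
$$y(s)\le C\mathsf R+C\sup_{[0,s]}|k|_1.\tag{3.2}$$

**Step 2: the weak norm.** We now treat transport as a source. For almost every $x$,
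$$\partial_sk=(\mathcal L_\rho-\theta)k+H,\qquad H=F_1+F_2-\varepsilon\xi\cdot\nabla_xk+2Q(b-G_\rho,k).$$
Since $q>1/2$, we have $\|F\|_{E_\rho}\le C\|F\|^-$. The weight of $E_\rho$ at a post-collisional velocity is at most the product of the weights at $v$ and $v_*$. The weak form of $Q$ therefore gives
$$\|Q(b-G_\rho,k)\|_{E_\rho}\le C\omega(s)\|k\|,\qquad\omega(s)=\sup_x\|\langle\xi\rangle(b-G_\rho)\|_{E_\rho}.$$
The function $\omega$ is bounded and tends to zero, by the assumptions on $b$.

Choose $\varphi_0,\dots,\varphi_3\in C_c^\infty$ dual to $1,\xi_1,\xi_2,\xi_3$, and set $\Pi k=k-\sum_j(\mathfrak mk)_j\varphi_j$. The operator $\mathcal L_\rho$ preserves the range of $\Pi$, so
$$\partial_s\Pi k=(\mathcal L_\rho-\theta)\Pi k+\Pi\big(H+\mathcal L_\rho(k-\Pi k)\big).$$
Time integrals of $\Pi k$ lie in the domain of $\mathcal L_\rho$, so Duhamel's formula applies. By (C2), for some $c>0$,
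$$|k(s)|_1\le C\mathsf R+C\int_0^se^{-c(s-s')}\omega(s')\|k(s')\|\,ds'.$$

**Step 3: conclusion.** Insert this bound in (3.2). For $s_0$ large, the contribution of $s'\ge s_0$ is at most $y(s)/2$. Hence
$$y(s)\le C\mathsf R+C\int_0^{\min(s,s_0)}y(s')\,ds'.$$
Grönwall's lemma concludes the proof, since $s_0$ is independent of $s_1$ and $\varepsilon$. $\square$

### 3.3. The reference solution

Let $g^0(s,x,\cdot)$ be the solution of (1.1) with datum $g^{\rm in}(x,\cdot)$.

**Proposition 3.3.** *The function $g^0$ is a cooling background, and it is tame in every $X_q$.*

*Proof.* Fix $q$, and let $\mathcal K$ be the closure of $\{g^{\rm in}(x,\cdot):x\in\mathbb R^3\}$ in $X_q$. These functions are uniformly Lipschitz and bounded by $Ce^{-r|\xi|}$. Hence $\mathcal K$ is a compact set of centered data, with masses bounded below.

**Step 1: perturbing one solution.** Let $b$ solve (1.1) with $b(0)\in\mathcal K$. By Lemma 3.1 and (C1), it is a cooling background independent of $x$. Consider
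$$\mathcal Ph-2Q(b,h)=Q(h,h),\qquad h(0)=h_0,$$
where $h_0(\xi)\in X_q$ is complex valued and has zero momentum. For the linear equation with a source of zero mass and momentum, $\mathfrak mh$ is constant in time. Proposition 3.2 and Lemma 2.1(a) thus give, by contraction, a global solution for small $h_0$. The map $h_0\mapsto h\in L^\infty(\mathbb R_+;X_q)$ is bounded, Lipschitz and holomorphic on a ball.

If $b(0)+h_0$ is a centered datum, then $b+h$ is the solution it generates. Indeed, the difference of the two solves the linearized equation around their average, and Lemma 2.3 applies with a smaller exponent.

**Step 2: uniformity.** Cover $\mathcal K$ by finitely many of these balls, with halved radii. There is then $r_2>0$ such that, around every point of $\mathcal K$, the solution map extends holomorphically to the ball of radius $r_2$ in the space of zero momentum, with a uniform bound. In particular, $g^0$ is bounded in $X_q$.

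The solution map is uniformly continuous from $\mathcal K$ to $L^\infty(\mathbb R_+;X_q)$, and $\rho\mapsto G_\rho$ is continuous in $L^1$. Using a finite net, we see that the convergence in (C1) is uniform on $\mathcal K$. As $q$ is arbitrary, $g^0$ is a cooling background.

**Step 3: derivatives.** Let $\pi_z$ be as in (2.8). For $\sum|z_j|\le r_0$, the map $z\mapsto(\pi_zg^{\rm in})(x,\cdot)\in X_q$ is holomorphic and bounded, uniformly in $x$ and $I$. It has zero momentum, by analytic continuation from real $z$. By Schwarz's lemma, after decreasing $r_0$, it stays within $r_2/2$ of $g^{\rm in}(x,\cdot)$.

Compose it with the solution map. We obtain a bounded holomorphic function of $z$ with values in $L^\infty(\mathbb R_+;X_q)$. For real $z$ it equals $(\pi_zg^0)(\cdot,x,\cdot)$, because (2.7) is a symmetry of (1.1). Cauchy's formula and (2.8) complete the proof. $\square$

Since $q$ is arbitrary and $D$ commutes with $\xi\cdot\nabla_x$, the function $\xi\cdot\nabla_xg^0$ is tame as well.

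## 4. Construction of the solution

From now on, $q=3/4$ and $0<\varepsilon\le T\le1$. In particular, $\tau\le2T$ on $[0,T]$.

### 4.1. The linear estimate in analytic norms

**Proposition 4.1.** *There are $\delta_0,C>0$ such that the following holds if $\delta\le\delta_0$ and $T\le\delta/C$. If $F_1$ has zero momentum, the solution of*
$$\mathcal Pk+k-2Q(g^0,k)=F_1+\mu^{-1}F_2+e^{-s}F_3,\qquad k(0)=0,\tag{4.1}$$
*satisfies*
$$N_1(k)\le C\big(N_1^-(F_1)+TN_0(F_2)+N_1(F_3)\big).$$

*Proof.* We assume that the right side is finite.

**Step 1: differentiation.** The function $k^I=D^Ik$ is bounded in $X_q$. It solves (4.1) with sources $D^IF_2$, $D^IF_3$ and
$$F_1^I=D^IF_1+2\sum_{I'\ne\emptyset}Q(D^{I'}g^0,D^{I\setminus I'}k),$$
where $I'$ runs over the subwords of $I$.

This is proved by induction on $|I|$. Apply a one-parameter group (2.7) to the equation. By Lemma 2.3, the difference quotients converge in $X_{q_-}$, for $q_-<q$, to the solution of the differentiated equation. By the same lemma, that solution is bounded in $X_q$.

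Note that $F_1^I$ has zero momentum. Moreover, since $g^0$ is tame,
$$\sum_{j\ge1}(1+j)\frac{\delta^j}{j!}[g^0]_j\le C\delta.\tag{4.2}$$

**Step 2: $N_1(k)$ is finite.** Let $k_\Lambda=e^{-\Lambda s}k$ and set
$$\mathsf f_n=[F_1]^-_n+\frac T{1+n}[F_2]_n+[F_3]_n.$$
Apply Lemma 2.3 to $k^I$ on $[0,t]$, and multiply by $e^{-nt/T}$. Using $\mu^{-1}ds=dt$ and (2.9), we find
$$[k_\Lambda]_n\le C\mathsf f_n+C\sum_{j=1}^n\binom nj[g^0]_j[k_\Lambda]_{n-j}.$$
Multiply by $(1+n)\delta^n/n!$ and sum over $n\le n_0$. By (4.2), the last term is absorbed for small $\delta$. Letting $n_0\to\infty$ gives $N_1(k_\Lambda)<\infty$. For fixed $\varepsilon$, the variable $s$ is bounded, so $N_1(k)<\infty$.

**Step 3: the uniform bound.** Let
$$H=\mu^{-1}D^IF_2+e^{-s}D^IF_3-\varepsilon\xi\cdot\nabla_xk^I.$$
Taking moments of the equation for $k^I$,
$$(\partial_s+1)\int k^I\,d\xi=\int(F_1^I+H)\,d\xi,\qquad\partial_s\int\xi k^I\,d\xi=\int\xi H\,d\xi.$$
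In the second identity, the term $+k$ in (4.1) cancels the growth due to the drift. Thus $\mathfrak mk^I$ is controlled by the other terms in Proposition 3.2. Since $\varepsilon\,ds=\sigma\,dt\le dt$, that proposition gives
$$\|k^I(t)\|\le C\sup_{[0,t]}\big(\|F_1^I\|^-+\|D^IF_3\|\big)+C\int_0^t\big(\|D^IF_2\|+\|\nabla_xk^I\|\big)dt'.$$
By (2.9),
$$[k]_n\le C\mathsf f_n+C\sum_{j=1}^n\binom nj[g^0]_j[k]_{n-j}+\frac{CT}{1+n}[k]_{n+1}.$$
After summation, the last two terms contribute at most $C(\delta+T/\delta)N_1(k)$. This is finite by Step 2, and it can be absorbed. $\square$

### 4.2. The fixed point

We look for a solution of (2.4)–(2.6) in the form
$$U=U^{\rm in}+\tau V,\qquad g=g^0+\tau k.$$
Write $Y=(V,k)$ and $\|Y\|_*=N_1(V)+N_1(k)$. Set $\mathcal F^0=\mathcal F(t,U^{\rm in},g^0)$ and
$$B_1(Y)=\frac{\mathcal F(t,U,g)-\mathcal F^0}\tau,\qquad B_2(Y)=\frac{\mathcal T_wg-\mathcal T_{w^{\rm in}}g^0}\tau.$$
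We have $\partial_s\tau=\tau$, $\ \mu\tau=e^{-t}$ and $\varepsilon/\tau=e^{-s}$. The system is therefore equivalent to
$$V=\frac1\tau\int_0^t\big(\mathcal F^0+\tau B_1(Y)\big)dt',\tag{4.3}$$
$$\mathcal Pk+k-2Q(g^0,k)=\big[e^t\mathcal T_{w^{\rm in}}g^0+\tau Q(k,k)\big]+\mu^{-1}B_2(Y)-e^{-s}\xi\cdot\nabla_xg^0,\tag{4.4}$$
with $k(0)=0$.

The bracket in (4.4) has zero momentum. Indeed, $g^0$ has zero momentum, and
$$\int\xi\,\mathcal T_wg\,d\xi=-w\cdot\nabla J-(\operatorname{div}w)J-J\cdot\nabla w.$$
The functions $\mathcal F^0$, $\mathcal T_{w^{\rm in}}g^0$ and $\xi\cdot\nabla_xg^0$ are tame.

**Lemma 4.2.** *Fix $\delta$ small. For every $R>0$ and all small enough $T$, the maps $B_1$ and $B_2$ are bounded and Lipschitz from $\{\|Y\|_*\le R\}$ to the norm $N_0$. The constants $C_{\delta,R}$ are independent of $\varepsilon$ and $T$.*

*Proof.* By Lemmas 2.4 and 2.5, the bilinear map $\mathcal T$ satisfies $N_0(\mathcal T_wg)\le C_\delta N_1(w)N_1(g)$. This settles $B_2$.

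The function $\mathcal F$ is a polynomial in $\sigma\le1$, in $U$, in the moments of $g$ of order at most two, and in their first derivatives in $x$. Its coefficients are analytic functions of $(\varrho,\mathfrak e,\rho)$ on $(0,\infty)^2\times(0,1)$.

On the ball, this triple differs from its tame initial value by $O(TR)$ in $N_1$. For small $\delta$ and $T$, Lemma 2.5(d) thus applies to the coefficients and to their first derivatives, on a fixed compact set. The differential of $\mathcal F$ is then bounded from $N_1$ to $N_0$, by Lemma 2.5(a),(b). We conclude by the mean value formula, in which the factor $\tau$ of the increment cancels the factor $\tau^{-1}$. $\square$

**Proposition 4.3.** *There are $\delta,R,T_0>0$ such that, for $0<\varepsilon\le T\le T_0$, the system (4.3)–(4.4) has a unique solution with $\|Y\|_*\le R$.*

*Proof.* Let $\mathcal S(Y)$ be obtained by inserting $Y$ in the right sides of (4.3)–(4.4). Since $t\le2\tau$, we have $N_1(\tau^{-1}\int_0^t\mathcal F^0)\le2N_1(\mathcal F^0)$. Proposition 4.1, Lemmas 2.5 and 4.2, and $\tau\le2T$ give, on the ball of radius $R$,
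$$\|\mathcal S(Y)\|_*\le C_1+C_{\delta,R}T,\qquad\|\mathcal S(Y)-\mathcal S(Y')\|_*\le C_{\delta,R}T\|Y-Y'\|_*.$$
Here $C_1$ is independent of $R$, $T$ and $\varepsilon$. Fix $\delta$, take $R=2C_1$, and then take $T_0$ small. The map $\mathcal S$ is a contraction of the ball. $\square$

## 5. End of the proof

### 5.1. Existence of a nonnegative solution

Undoing the change of variables gives a solution of (TS$_\varepsilon$) on $[0,T]$. The fields $\rho,\alpha,\varrho,\mathfrak e$ stay within $O(T)$ of their initial values, so they are bounded below for small $T$. It remains to check that $g\ge0$.

The fields $D$ span all directions where $\xi\ne0$. There, $g$ is a $C^1$ solution of
$$\partial_tg+(w+\sigma\xi)\cdot\nabla_xg+(\mu\xi-\xi\cdot\nabla w)\cdot\nabla_\xi g+\mu(3+\nu[g])g=\mu Q^+(g,g),$$
with $\nu[g]\ge c|\xi|-C$. The characteristics preserve the set $\{\xi\ne0\}$.

In this paragraph, constants may depend on $\varepsilon$. The negative part $g_-$ vanishes initially. It is a subsolution, with source
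$$\mu\big(Q^+(g_-,|g|)+Q^+(|g|,g_-)\big)\le C\langle\xi\rangle^{1-q}M\|g_-\|.$$
Along characteristics, $e^{-\Lambda t}g_-/M$ is damped at a rate at least
$$\Lambda+c|\xi|-C(1+|\xi|^q)\ge c'(\Lambda+\langle\xi\rangle)$$
for large $\Lambda$. Hence $\sup e^{-\Lambda t}\|g_-\|\le C\Lambda^{-q}\sup e^{-\Lambda t}\|g_-\|$, and so $g_-=0$. This proves item 1.

### 5.2. Convergence

Let $Z^\varepsilon=(\rho^\varepsilon,U^\varepsilon)$, and write (TF) in nonconservative form as $\partial_tZ=\mathcal G(Z)$. Since $g^0$ has zero momentum,
$$\sigma J=\sigma\tau\int\xi k\,d\xi=\varepsilon e^{-t}\int\xi k\,d\xi.\tag{5.1}$$
The continuity equation, (2.4) and (2.6) therefore read
$$\partial_tZ^\varepsilon=\mathcal G(Z^\varepsilon)+\varepsilon\mathcal E_1^\varepsilon+\sigma^2\mathcal E_2^\varepsilon,\qquad N_0(\mathcal E_1^\varepsilon)+N_0(\mathcal E_2^\varepsilon)\le C.$$
The term $\mathcal E_2^\varepsilon=(\alpha\varrho)^{-1}\int|\xi|^2g\,d\xi$ appears only in the energy equation.

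Let $N_i'$ be the norms with radius $\delta/2$, so that $N_1'\le N_0$. We have
$$\int_0^T\sigma^2dt\le\varepsilon\int_0^\infty e^{-s}ds=\varepsilon.$$
The time integrals of both error terms are thus $O(\varepsilon)$ in $N_1'$. As in Lemma 4.2, $\mathcal G$ is Lipschitz from $N_1'$ to $N_0'$ on an $O(T)$ neighborhood of the initial datum. By Lemma 2.5(c), for $\varepsilon,\varepsilon'\le T$,
$$N_1'(Z^\varepsilon-Z^{\varepsilon'})\le CT\,N_1'(Z^\varepsilon-Z^{\varepsilon'})+C(\varepsilon+\varepsilon').$$
Here $C$ is independent of $T$, and we fix $T\le T_0$ with $CT\le1/2$.

It follows that $Z^\varepsilon$ converges to a solution $W$ of (TF), with $N_1'(Z^\varepsilon-W)\le C\varepsilon$. By (5.1), the mean velocity $j_f/\rho_f=w^\varepsilon+\sigma J/\rho^\varepsilon$ differs from $w^\varepsilon$ by $O(\varepsilon)$ in $N_0$. Since the $\partial_{x_j}$ are among the fields $D$, item 2 follows.

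### 5.3. The cooling law

Let $w$ now denote the limit velocity. We know that $0\le g\le CM$ and $|w^\varepsilon-w|\le C\varepsilon\le C\sigma$. Hence
$$f^\varepsilon\le C\sigma^{-3}M\big((v-w)/\sigma\big).$$
As $\sigma\simeq h$, this gives both upper bounds in item 3.

Moreover, $f^\varepsilon\le C\sigma^{-3}$ and $\rho_{f^\varepsilon}\ge1/C$. For small $c$, at least half of the mass therefore lies in $\{|v-w|\ge c\sigma\}$. This gives the lower bound, and completes the proof of Theorem 1.4. $\square$

## 6. Generalization to a viscous gas

Let $\mathbb L=\Delta+\nabla\operatorname{div}$ be the viscous operator of [EHK].

**Theorem 6.1.** *Add $\zeta\mathbb Lu$, with $\zeta\in[0,1]$, to the right side of the gas momentum equation in* (TS$_\varepsilon$) *and in* (TF). *Then Theorems 1.2 and 1.4 remain true, with $T$ and $C$ independent of $\zeta$.*

*Proof.* **Step 1: Hölder norms.** In the definition of $N_i$, replace each norm $\|F\|$ by
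$$\|F\|+\sup_{y\ne0}|y|^{-1/2}\|F(\cdot+y)-F\|,$$
where the translation acts on $x$. Tame functions remain tame. Lemma 2.5 is unchanged, except that the bound in (d) also depends on $[Z]_0$.

If $k$ solves (4.1), then $k(\cdot+y)-k$ solves the same equation, with the increments of the sources and the extra term $2Q(g^0(\cdot+y)-g^0,k(\cdot+y))$. This term has zero momentum, and its norm $\|\cdot\|^-$ is at most $C|y|^{1/2}\|k\|$ in terms of the old norm of $k$. The estimates for each $k^I$, and hence Proposition 4.1, thus hold in the new norms.

**Step 2: the parabolic estimate.** Let $a=1/(\alpha\varrho)$, with initial value $a_0$. Consider
$$\partial_t\phi-\zeta a_0\mathbb L\phi=F,\qquad\phi(0)=0.$$
The classical Schauder estimate gives $\Lambda_0$ and $C$ such that, for $\Lambda\ge\Lambda_0$ and all $t$,
$$\sup_{[0,t]}e^{-\Lambda t'}\big(\Lambda\|\phi\|_{C^{1/2}}+\zeta\|\nabla^2\phi\|_{C^{1/2}}\big)\le C\sup_{[0,t]}e^{-\Lambda t'}\|F\|_{C^{1/2}}.$$
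For $\zeta=1$ and constant $a_0$, it follows from the decay $e^{-c4^jt}$ of dyadic blocks. Variable $a_0$ is handled by freezing coefficients. The case $0<\zeta<1$ follows by rescaling time, and $\zeta=0$ is immediate.

The commutator of $D$ with a homogeneous second order operator with constant coefficients is an operator of the same kind. Hence
$$D^I(a_0\mathbb L\phi)-a_0\mathbb LD^I\phi=\sum_{I'\ne\emptyset}c_{I'}\nabla^2D^{I\setminus I'}\phi,\qquad\|c_{I'}\|\le C^{|I'|}|I'|!.$$
A similar formula holds for $[D^I,\nabla^2]$.

Apply the Schauder estimate to $D^I\phi$ with $\Lambda=(1+|I|)/T$, justifying the differentiation by difference quotients. On summation, the commutators carry a factor $O(\delta)$ and are absorbed, as in Step 2 of Proposition 4.1. For either of the nondecreasing weights $\vartheta=1$ and $\vartheta=\tau$, we obtain
$$T^{-1}N_1(\phi/\vartheta)+N_0(\zeta\nabla^2\phi/\vartheta)\le CN_0(F/\vartheta).\tag{6.1}$$

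**Step 3: existence.** Write $u=u^0+\phi$, where
$$u^0=u^{\rm in}+\int_0^t(\mathcal F^0_u+\zeta a_0\mathbb Lu^{\rm in})\,dt'.$$
The function $(u^0-u^{\rm in})/\tau$ is tame. We replace the $u$-component of (4.3) by
$$\partial_t\phi-\zeta a_0\mathbb L\phi=\tau B_{1,u}(Y)+\zeta(a-a_0)\mathbb L(u^0+\phi)+\zeta a_0\mathbb L(u^0-u^{\rm in}),$$
and we add $T^{1/2}N_0(\zeta\nabla^2\phi/\tau)$ to $\|Y\|_*$.

On the ball of radius $R$, we have $N_0(\zeta\nabla^2\phi)\le2T^{1/2}R$ and $N_0((a-a_0)/\tau)\le C_{\delta,R}$. The right side divided by $\tau$ is thus bounded and Lipschitz in $N_0$. By (6.1), the proof of Proposition 4.3 applies, with $T^{1/2}$ in place of $T$ as the small factor.

**Step 4: convergence.** The difference $\psi=u^\varepsilon-u^{\varepsilon'}$ solves
$$\partial_t\psi-\zeta a_0\mathbb L\psi=(a^\varepsilon-a_0)\zeta\mathbb L\psi+(a^\varepsilon-a^{\varepsilon'})\zeta\mathbb Lu^{\varepsilon'}+H,$$
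where $N_0'(H)\le CN_1'(Z^\varepsilon-Z^{\varepsilon'})+C(\varepsilon+\varepsilon')$. Since $N_0'(a^\varepsilon-a_0)\le CT$, the first term is absorbed in (6.1). Also $N_0'(\zeta\mathbb Lu^{\varepsilon'})\le C$. Therefore
$$N_1'(\psi)\le CT\big(N_1'(Z^\varepsilon-Z^{\varepsilon'})+\varepsilon+\varepsilon'\big).$$
The rest of Section 5 is unchanged. $\square$

## Appendix A. Stability of cooling for $\lambda\ge\lambda_0$

We use the following result of Mischler and Mouhot [MM2, Theorem 1.1 (i), (iii), (iv), and the semigroup estimates of Section 5]. Their drift coefficient is $1-\lambda$, which reduces to ours by rescaling $s$ and $\xi$.

- There is $\lambda_*<1$ such that, for $\lambda\in[\lambda_*,1)$, the profile $G$ exists, is unique, and satisfies (C2).
- For each $M_0$ there is $\lambda_{**}(M_0)<1$ such that the following holds for $\lambda\in[\lambda_{**},1)$. Let $F\ge0$ solve $\partial_tF=Q(F,F)$, with initial mass one, momentum zero, energy one and third moment at most $M_0$. Then $t^{-3}F(t,\xi/t)\to G$ in $L^1$.

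The second threshold depends on the datum. We remove this dependence.

**Proposition A.1.** *There is an absolute constant $\lambda_0<1$ such that cooling is stable for all $\lambda\in[\lambda_0,1)$.*

*Proof.* Let $F$ be issued from a centered datum of mass one, and let $m_k=\int|v|^kF\,dv$. Property (C1) for this datum is the convergence stated above. That convergence is unaffected by time shifts and by the scaling $F\mapsto\ell^3F(t/\ell,\ell v)$. It thus suffices to show that $y=m_4/m_2^2$ falls below an absolute constant at some time. All constants $c,C$ below are absolute.

Let $v',v_*'$ be the post-collisional velocities. For $\lambda=1$, they are antipodal and uniformly distributed on the sphere with diameter $[v,v_*]$. The average of $|v'|^4+|v_*'|^4$ is then at most $\frac23(|v|^2+|v_*|^2)^2$. For $\lambda<1$, each of them moves by at most $(1-\lambda)|v-v_*|$.

Hence, for $\lambda$ close to $1$, the average of $|v'|^4+|v_*'|^4-|v|^4-|v_*|^4$ is at most
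$$-\tfrac14(|v|^4+|v_*|^4)+\tfrac43|v|^2|v_*|^2.$$
Using $\int|v-v_*|F(v_*)\,dv_*\ge|v|$ and the energy dissipation, we get
$$m_4'\le-cm_5+Cm_2m_3,\qquad m_2'\ge-C(1-\lambda)m_3.$$
By log-convexity, $m_3m_4\le m_2m_5$. For $\lambda$ close to $1$, it follows that
$$y'\le\frac{m_3}{m_2}\Big(C-\frac c2\,y\Big).$$

In particular, $y$ is bounded. Since $m_3\le y^{1/2}m_2^{3/2}$, the inequality for $m_2$ shows that $(1+t)m_2^{1/2}$ is bounded below. As $m_3/m_2\ge m_2^{1/2}$, we have $\int_0^\infty m_3/m_2\,dt=\infty$. Therefore $y\le4C/c$ for large times.

After normalizing the energy at such a time, the third moment is at most $M_0=(4C/c)^{1/2}$. We take $\lambda_0$ larger than $\lambda_*$, $\lambda_{**}(M_0)$ and the thresholds used above. $\square$

## References

[ALT] R. Alonso, B. Lods, I. Tristani, *Fluid dynamic limit of Boltzmann equation for granular hard-spheres in a nearly elastic regime*, arXiv:2008.05173.

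[BDD] C. Buet, B. Després, L. Desvillettes, *Linear stability of thick sprays equations*, J. Stat. Phys. 190 (2023).

[BDFG] D. Bian, B. Després, V. Fournet, E. Grenier, *Landau damping in mixed hyperbolic-kinetic systems and thick sprays*, arXiv:2505.02295.

[DM] L. Desvillettes, J. Mathiaud, *Some aspects of the asymptotics leading from gas-particles equations towards multiphase flows equations*, J. Stat. Phys. 141 (2010).

[EHK] L. Ertzbischoff, D. Han-Kwan, *On well-posedness for thick spray equations*, arXiv:2303.09467.

[FR] F. Filbet, T. Rey, *A rescaling velocity method for dissipative kinetic equations. Applications to granular media*, J. Comput. Phys. 248 (2013).

[GJV] T. Goudon, P.-E. Jabin, A. Vasseur, *Hydrodynamic limit for the Vlasov–Navier–Stokes equations I, II*, Indiana Univ. Math. J. 53 (2004).

[GPV] I. M. Gamba, V. Panferov, C. Villani, *Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation*, Arch. Ration. Mech. Anal. 194 (2009).

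[Gr] E. Grenier, *Oscillations in quasineutral plasmas*, Comm. Partial Differential Equations 21 (1996).

[Gu] Y. Guo, *Decay and continuity of the Boltzmann equation in bounded domains*, Arch. Ration. Mech. Anal. 197 (2010).

[IH] M. Ishii, T. Hibiki, *Thermo-Fluid Dynamics of Two-Phase Flow*, Springer, 2006.

[JR] P.-E. Jabin, T. Rey, *Hydrodynamic limit of granular gases to pressureless Euler in dimension 1*, Quart. Appl. Math. 75 (2017).

[Me] G. Métivier, *Remarks on the well-posedness of the nonlinear Cauchy problem*, Contemp. Math. 368 (2005).

[MM1] S. Mischler, C. Mouhot, *Cooling process for inelastic Boltzmann equations for hard spheres, Part II*, J. Stat. Phys. 124 (2006).

[MM2] S. Mischler, C. Mouhot, *Stability, convergence to self-similarity and elastic limit for the Boltzmann equation for inelastic hard spheres*, Comm. Math. Phys. 288 (2009).

[MMR] S. Mischler, C. Mouhot, M. Rodriguez Ricard, *Cooling process for inelastic Boltzmann equations for hard spheres, Part I*, J. Stat. Phys. 124 (2006).

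[MV] A. Mellet, A. Vasseur, *Asymptotic analysis for a Vlasov–Fokker–Planck/compressible Navier–Stokes system of equations*, Comm. Math. Phys. 281 (2008).

[Ne] E. Nelson, *Analytic vectors*, Ann. of Math. 70 (1959).

[Ni] T. Nishida, *Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation*, Comm. Math. Phys. 61 (1978).

[OR] P. J. O'Rourke, *Collective drop effects on vaporizing liquid sprays*, Ph.D. thesis, Princeton University, 1981.

[Sm] J. Smulevici, *Small data solutions of the Vlasov–Poisson system and the vector field method*, Ann. PDE 2 (2016).

[UA] S. Ukai, K. Asano, *The Euler limit and initial layer of the nonlinear Boltzmann equation*, Hokkaido Math. J. 12 (1983).
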